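\documentclass[12pt]{article}

\usepackage{latexsym,amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}}
\newcommand{\X}{{\bf X}}
\newcommand{\Y}{{\bf Y}}
\newcommand{\M}{{\bf M}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\F}{{\cal F}}

\begin{document}

\title{On the number of finite lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\ell(n)$ denote the number of lattices on $n$ elements. We show that
$\log_2\ell(n)=(1+o(1))(n/2)^{3/2}$. This closes the gap between the lower
bound of Klotz and Lucht (1971) and the upper bound of Kleitman and Winston
(1980), in favor of the former. The proof partly resembles the entropy method used by
Kahn and by Galvin and Tetali to count graph homomorphisms.

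We also show that the largest possible number of covering pairs in an
$n$-element lattice is asymptotic to $(n/2)^{3/2}$. Almost every lattice has
about half this number, and consists, up to $o(n)$ elements, of two antichains
of equal size.
\end{abstract}

\section{Introduction}

Let $L$ be a partial order on $[n]=\{1,\ldots,n\}$. It is a {\em lattice} if
any two elements $x,y$ have a least upper bound $x\vee y$ and a greatest lower
bound $x\wedge y$. We write $x\lessdot y$ if $x<y$ and no element lies strictly
between them. In this case $(x,y)$ is a {\em covering pair}, $y$ is an
{\em upper cover} of $x$, and $x$ is a {\em lower cover} of $y$. Set
$$\ell(n)=|\{L:L\mbox{ is a lattice on }[n]\}|.$$
All logarithms are to base $2$, except where written $\ln$.

The order of magnitude of $\log\ell(n)$ has long been known. The lower bound
below is due to Klotz and Lucht \cite{KL}, and the upper bound to Kleitman and
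Winston \cite{KW80}.

\begin{thm}\label{old}
With $c_1=2^{\sqrt2/4}=1.27\ldots$ and $c_2=6.11\ldots$,
$$c_1^{(1+o(1))n^{3/2}}\leq \ell(n)\leq c_2^{(1+o(1))n^{3/2}}.$$
\end{thm}

For the lower bound one takes a projective plane with about $n/2$ points, keeps
an arbitrary subset of its incidences, and adds a least and a greatest element.
To our knowledge neither constant has since been improved. Our main result is
that $c_1$ is the correct one.

\begin{prop}\label{main}
As $n\rightarrow\infty$,
$$\log\ell(n)=(1+o(1))(n/2)^{3/2}.$$
\end{prop}

Since $\log n!=o(n^{3/2})$, the same formula holds for unlabeled lattices. It
also holds for semilattices, as a finite meet-semilattice becomes a lattice
when a greatest element is adjoined.

Kleitman and Rothschild \cite{KR} proved that almost every partial order
consists of three antichains, of sizes about $n/4$, $n/2$ and $n/4$. We obtain
an approximate counterpart for lattices.

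\begin{prop}\label{typical}
For each $\gamma>0$ there is $c>0$ such that, for large $n$, all but a
$2^{-cn^{3/2}}$ fraction of the lattices on $[n]$ have the following
properties.
\begin{enumerate}
\item[(i)] The number of covering pairs is within $\gamma n^{3/2}$ of
$\frac12(n/2)^{3/2}$.
\item[(ii)] There are disjoint antichains $A'$ and $B'$, each of size at least
$(1/2-\gamma)n$, such that all but $\gamma n^{3/2}$ of the covering pairs lie
in $A'\times B'$.
\end{enumerate}
\end{prop}

The corresponding extremal problem was studied by Bollob\'as and Rival
\cite{BR}, who showed that an $n$-element lattice has $O(n^{3/2})$ covering
pairs. Here too we find the constant.

\begin{prop}\label{covers}
The maximum number of covering pairs in a lattice on $[n]$ is
$(n/2)^{3/2}+O(n^{4/3})$.
\end{prop}

\medskip

The closest earlier work concerns $C_4$-free graphs (graphs with no cycle of
length four). Kleitman and Winston \cite{KW82} showed that there are
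$2^{O(n^{3/2})}$ of these on $[n]$. The sharp constant, asked for by Erd\H{o}s,
was recently found by Yang \cite{Y1}; see \cite{Y2} for other complete
bipartite graphs.

\begin{thm}\label{yang}
The number of $C_4$-free graphs on $[n]$ is $2^{(1/2+o(1))n^{3/2}}$.
\end{thm}

This does not settle the problem for lattices. The covering graph of a lattice
may contain many $4$-cycles, and in any case the exponent in Theorem \ref{yang}
exceeds the one in Proposition \ref{main} by a factor of $\sqrt2$. We will show
(Lemma \ref{twolevel}) that the lattice axioms force all but $O(n^{4/3})$ of
the covering pairs to run from some set to its complement. We then use the
following bound.

\begin{prop}\label{bip}
Uniformly over partitions $[n]=A\cup B$, the logarithm of the number of
$C_4$-free bipartite graphs with classes $A$ and $B$ is at most
$$\frac{|A|\sqrt{|B|}+|B|\sqrt{|A|}}{2}+o(n^{3/2}).$$
\end{prop}

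This is the bipartite companion of Theorem \ref{yang}, and priority for sharp
counts of this kind belongs to \cite{Y1,Y2}. It is not a formal consequence of
that theorem, and Proposition \ref{typical} needs more than the count, so we
give a full proof.

\medskip

Our use of entropy resembles that of Galvin and Tetali \cite{GT}, who extended an argument of
Kahn \cite{Kahn} to count homomorphisms from a regular bipartite graph. They
express the logarithm of the count as an entropy and distribute it over
neighborhoods by Shearer's lemma. In each neighborhood they reveal an
inexpensive pattern, after which only a local count remains. For us the pattern
is a host graph, together with a partition of the host edges at each vertex
into ``cells'', each of which contributes at most one edge. Shearer's lemma,
applied to the cover by cells, then gives $\ell(n)\leq 1.33^{n^{3/2}}$ for
large $n$. To reach $c_1$ we sharpen this last step (Lemma \ref{match}).

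Cells of size greater than one cannot be ignored. Following Morris and Saxton
\cite{MS}, one may double each vertex of a $C_4$-free graph and replace each
edge by any of the seven matchings of $K_{2,2}$. This attains
$2^{-3/2}\log7=0.992\ldots$ times the exponent in Proposition \ref{main}, which
is why Lemma \ref{match} requires some numerical care.

Our argument gives no useful rate in Proposition \ref{main}. We conjecture that
$\log\ell(n)=(n/2)^{3/2}+O(n^{3/2-c})$ for some $c>0$.

\medskip

Section \ref{sectionentropy} collects the entropy tools and proves the lemma
from which the pattern is built. The propositions are proved in Section
\ref{sectionproofs}.

\section{Entropy}\label{sectionentropy}

All random variables take finitely many values. We write $H(\X)$ for entropy,
$H(\X|\Y)$ for conditional entropy, $I(\X;\Y)=H(\X)-H(\X|\Y)$ for mutual
information, and $h$ for the binary entropy function. We use the chain rule,
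the fact that conditioning does not increase entropy, and the bound
$H(\X)\leq\log|{\rm range}(\X)|$, which is an equality for uniform $\X$.

If $\X$ is a random subset of a finite set $V$, then $\X_e$ denotes the
indicator of $\{e\in\X\}$, and $\X_W=(\X_e:e\in W)$. Shearer's lemma
\cite{CFGS} reads as follows.

\begin{lemma}\label{shearer}
If $W_1,\ldots,W_r\subseteq V$ cover each element of $V$ at least $t$ times,
then $tH(\X)\leq\sum_iH(\X_{W_i})$.
\end{lemma}

Covering by singletons and using the concavity of $h$, we get
\begin{equation}\label{sparse}
H(\X)\leq Nh(p)\quad\mbox{if $|V|\leq N$, $\E|\X|\leq pN$ and $p\leq1/2$.}
\end{equation}
Pinsker's inequality implies that if $Q$ is an event of positive probability
determined by $\X_W$, then
\begin{equation}\label{pinsker}
I(\X_e;\X_W)\geq\PP(Q)\big(\PP(e\in\X\,|\,Q)-\PP(e\in\X)\big)^2.
\end{equation}

The next lemma says that, at a small cost in entropy, all exclusions among a
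few elements can be attributed to a linear number of pairs. Removing
correlations by conditioning is a known device; see Raghavendra and Tan
\cite{RT} and Kozma and Samotij \cite{KS}. The conclusion is close to that of
the container lemma of Campos and Samotij \cite{CS}.

\begin{lemma}\label{pattern}
For each $\delta\in(0,1)$ there is $\Lambda$ such that the following holds. Let
$\F$ be a non-empty family of subsets of an $N$-element set $V$. Then there are
a non-empty $\F'\subseteq\F$, a set $C\subseteq V$ and a set ${\cal D}$ of at
most $\Lambda N$ two-element subsets of $V$ such that, for $\X$ uniform on
$\F'$,
\begin{enumerate}
\item[(a)] $H(\X)\geq\log|\F|-\delta N$;
\item[(b)] $\E|\X\setminus C|\leq2\delta N$;
\item[(c)] $\PP(W\subseteq\X)\geq(\delta/2)^{|W|}$ for each $W\subseteq C$ of
size at most $4$ that contains no member of ${\cal D}$.
\end{enumerate}
\end{lemma}

\noindent{\em Proof: }Choose a non-empty $\F'\subseteq\F$ to maximize
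$$H(\X)-\delta\sum_{e\in V}H(\X_e),$$
where $\X$ is uniform on $\F'$. Comparison with $\F$ itself gives (a). For any
$R\subseteq V$, conditioning on a value of $\X_R$ leaves $\X$ uniform on a
subfamily. So maximality gives
$$H(\X|\X_R)-\delta\sum_eH(\X_e|\X_R)\leq H(\X)-\delta\sum_eH(\X_e),$$
that is,
\begin{equation}\label{info}
\delta\sum_{e\in V}I(\X_e;\X_R)\leq H(\X_R)\leq|R|.
\end{equation}

Set $C_0=\{e:\PP(e\in\X)\geq\delta\}$. Say that a set
$W\subseteq V\setminus\{e\}$ of size at most $3$ {\em obstructs} $e\in C_0$ if
$$\PP(W\subseteq\X)\geq(\delta/2)^{|W|}\quad\mbox{and}\quad
\PP(e\in\X\,|\,W\subseteq\X)<\delta/2.$$
Such a $W$ is non-empty, and by (\ref{pinsker}) it satisfies
$I(\X_e;\X_W)\geq\theta$, where $\theta=(\delta/2)^5$.

Put $\tau=\theta\delta^2/2$ and $r=\lceil\tau^{-3}\rceil$. Let $C_1$ consist of
those $e\in C_0$ that have $r$ pairwise disjoint obstructing sets. Form $R$ by
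including each element of $V$ independently with probability $\tau$. For
$e\in C_1$, the probability that $R$ contains a set obstructing $e$ is at least
$1-(1-\tau^3)^r\geq1/2$. Averaging (\ref{info}) over $R$ therefore gives
$\delta\theta|C_1|/2\leq\tau N$, so $|C_1|\leq\delta N$. Thus
$C=C_0\setminus C_1$ satisfies (b).

For $e\in C$, let $D(e)$ be the union of a maximal collection of pairwise
disjoint sets obstructing $e$. Then $|D(e)|\leq3r$, and every set obstructing
$e$ meets $D(e)$. Take ${\cal D}=\{\{e,e'\}:e\in C,\ e'\in D(e)\}$ and
$\Lambda=3r$.

We prove (c) by induction on $|W|$, the empty set being trivial. Pick $e\in W$
and set $W'=W\setminus\{e\}$. By induction
$\PP(W'\subseteq\X)\geq(\delta/2)^{|W'|}$. Since $W'$ misses $D(e)$, it does
not obstruct $e$. Hence $\PP(e\in\X\,|\,W'\subseteq\X)\geq\delta/2$, as
required. \qed

\section{Proofs}\label{sectionproofs}

We identify graphs on $[n]$ with their edge sets, and write $N_\Gamma(u)$ for
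the neighborhood of $u$ in $\Gamma$. A {\em cherry} is a path with two edges;
it has a center and two ends. Throughout,
$$m=n^{3/2},\qquad\nu=(n/2)^{3/2}.$$
For a partition $[n]=A\cup B$ set $\psi(A,B)=|A|\sqrt{|B|}+|B|\sqrt{|A|}$. Then
\begin{equation}\label{psi}
\psi(A,B)=\sqrt{|A||B|}\left(\sqrt{|A|}+\sqrt{|B|}\right)
\leq\sqrt{2n|A||B|}\leq2\nu.
\end{equation}

In a $C_4$-free graph, two vertices are the ends of at most one cherry. So if
all neighbors of a vertex set $Z$ lie in a set of size $t$, the degrees satisfy
$\sum_{z\in Z}d(z)(d(z)-1)\leq t^2$. By Cauchy--Schwarz this gives the familiar
bound
\begin{equation}\label{kst}
\sum_{z\in Z}d(z)\leq t\sqrt{|Z|}+|Z|.
\end{equation}

Our first lemma reduces lattices to bipartite graphs.

\begin{lemma}\label{twolevel}
For each lattice on $[n]$ there is a partition $[n]=A\cup B$ such that at most
$5n^{4/3}$ covering pairs lie outside $A\times B$. The covering pairs in
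$A\times B$ form a $C_4$-free bipartite graph.
\end{lemma}

\noindent{\em Proof: }A common upper cover of distinct elements $x,y$ must
equal $x\vee y$, so there is at most one. This gives the second assertion for
any partition.

Set $k=\lceil n^{1/3}\rceil$. Let $A$ be the set of elements with at least $2k$
upper covers, let $B=[n]\setminus A$, and let $Z$ be the set of elements with
more than $k$ upper covers in $A$. Write $U(x)=\{y:y\geq x\}$. We claim that
\begin{equation}\label{upsets}
|U(a)\setminus U(b)|\geq k^2\quad\mbox{whenever $a\in Z$ and $a\lessdot b$.}
\end{equation}
Choose distinct upper covers $b_1,\ldots,b_k\in A$ of $a$, all different from
$b$. Each $b_i$ is incomparable with $b$, so an upper cover of $b_i$ that lies
in $U(b)$ must equal $b_i\vee b$. Also, $b_i$ shares at most one upper cover
with each other $b_j$. Hence $b_i$ has at least $2k-1-(k-1)=k$ upper covers
that lie outside $U(b)$ and cover no other $b_j$. All of these lie in $U(a)$,
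and (\ref{upsets}) follows.

If $a,a'$ are distinct lower covers of $b$, then $a\vee a'=b$, and so
$U(a)\cap U(a')=U(b)$. Thus for fixed $b$ the sets $U(a)\setminus U(b)$ with
$a\lessdot b$ are pairwise disjoint. By (\ref{upsets}), $b$ has at most $n/k^2$
lower covers in $Z$. So at most $n^2/k^2$ covering pairs have their lower
element in $Z$.

An element of $B$ has fewer than $2k$ upper covers, and an element of
$A\setminus Z$ has at most $k$ upper covers in $A$. The number of covering
pairs outside $A\times B$ is therefore at most
$2kn+n^2/k^2\leq5n^{4/3}$. \qed

\medskip

\noindent{\em Proof of Proposition \ref{covers}: }Take $A,B$ from Lemma
\ref{twolevel}. Apply (\ref{kst}) to each class and average. By (\ref{psi}),
there are at most $\nu+n/2$ covering pairs in $A\times B$, which gives the
upper bound.

For the lower bound we use the construction behind Theorem \ref{old}. For large
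$x$ there is a prime in $[x-x^{2/3},x]$ (Ingham \cite{Ingham}). Let $q$ be such
a prime for $x=\sqrt{n/2}-1$. The projective plane of order $q$ has at most
$n-2$ points and lines in total, and at least $q^3=\nu-O(n^{4/3})$ incidences.
Choose any set of these incidences, and put a point below a line when their
incidence has been chosen. Add a least and a greatest element, and make any
spare elements comparable only to these two. The result is a lattice, and the
chosen incidences are exactly its covering pairs between points and lines.
Choosing all of them completes the proof. \qed

\medskip

Different choices of incidences give different lattices, so we also have
\begin{equation}\label{lower}
\log\ell(n)\geq\nu-O(n^{4/3}).
\end{equation}

We turn to the local count. For a simple graph $G$, let $\mu(G)$ be the number
of matchings (including the empty one), let $\kappa(G)$ be the number of
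components consisting of a single edge, and set $S(G)=\sum_v\sqrt{d(v)}$. The
stars of $G$ cover each edge twice, and a matching meets the star at $v$ in one
of $1+d(v)$ ways. So Lemma \ref{shearer} gives
$$\log\mu(G)\leq\frac12\sum_v\log(1+d(v))\leq\frac{\log5}{4}\,S(G).$$
Since $2\kappa(G)\leq S(G)$, the next lemma lowers the constant
$(\log5)/4=0.58\ldots$ to $1/2$. It also shows that $1/2$ is approached only
when single edges dominate.

\begin{lemma}\label{match}
For any simple graph $G$,
$$\log\mu(G)\leq0.499\,S(G)+0.002\,\kappa(G).$$
\end{lemma}

\noindent{\em Proof: }Set $f(0)=0$, $f(1)=0.47$ and $f(d)=0.499\sqrt d$ for
$d\geq2$, and put
$$F(G)=\sum_vf(d(v))+0.06\,\kappa(G).$$
A single-edge component contributes $1$ to $F(G)$, so
$F(G)\leq0.499\,S(G)+0.002\,\kappa(G)$. We prove $\mu(G)\leq2^{F(G)}$ by
induction on the number of vertices. We may assume that $G$ is connected. Let
$\Delta$ be its maximum degree.

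If $\Delta\leq1$ there is equality. Suppose $\Delta=2$, and note that
$2^{f(2)}>1.63$. The paths on three and four vertices have $\mu=3$ and $5$,
while $2^F>3.1$ and $5.09$ respectively. The cycles on three and four vertices
have $\mu=4$ and $7$, while $2^F>4.3$ and $7.05$. For both paths and cycles,
$\mu$ obeys the Fibonacci recurrence in the number of vertices. Since
$1.63^2>1.63+1$, the bound holds for all of them.

Now let $\Delta\geq3$. Write $f'(d)=f(d)-f(d-1)$, and observe that
$$f'(1)>f'(2)>f'(2)-0.06>f'(3)>f'(4)>\cdots.$$
Let $v$ have degree $\Delta$. Call a neighbor $u$ of $v$ {\em special} if it
lies in a single-edge component of $G-v$. For special $u$ set
$$\alpha_u=f'(2)-0.06,\qquad\beta_u=1,$$
and for any other neighbor $u$, of degree $d$ in $G$, set
$$\alpha_u=f'(d),\qquad\beta_u=f(d-1)+(d-1)f'(\Delta).$$
When a vertex is deleted, each newly created single-edge component contains a
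neighbor of that vertex whose degree has dropped from $2$ to $1$. Charging the
term $0.06$ to this neighbor, we obtain
$$F(G)-F(G-v)\geq f(\Delta)+\sum_{u\sim v}\alpha_u,\qquad
F(G-v)-F(G-v-u)\geq\beta_u.$$
Since $\mu(G)=\mu(G-v)+\sum_{u\sim v}\mu(G-v-u)$, it is enough to show that
\begin{equation}\label{step}
1+\sum_{u\sim v}2^{-\beta_u}\leq2^{f(\Delta)+\sum_{u\sim v}\alpha_u}.
\end{equation}

For $\lambda>0$ and all real $x$ we have $2^x\geq\lambda x-g(\lambda)$, where
$g(\lambda)=\lambda\log(\lambda/(e\ln2))$. So (\ref{step}) holds if there are
$\lambda>0$ and $\zeta$ with
\begin{equation}\label{two}
2^{-\beta_u}-\lambda\alpha_u\leq\zeta\ \mbox{ for all $u\sim v$},
\qquad 1+\Delta\zeta+g(\lambda)\leq\lambda f(\Delta).
\end{equation}
For $\Delta\leq8$ the table gives $\lambda$ and $\zeta$, followed by upper
bounds on $2^{-\beta_u}-\lambda\alpha_u$ for each kind of neighbor. The last
row uses $f'(\Delta)\geq f'(8)$.
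$$
\begin{array}{c|cc|cccccc}
\Delta&\lambda&\zeta&\mbox{special}&d=1&d=2&d=3&d=4&5\leq d\leq8\\ \hline
3&2&0.18&0.149&0.06&0.176&0.175&&\\
4&2&0.2&0.149&0.06&0.187&0.193&0.149&\\
5,\ldots,8&3&0.065&0&0&0&0.065&0.054&0.036
\end{array}
$$
In these cases the second condition in (\ref{two}) follows from $g(2)<0.173$
and $g(3)<2.014$.

For $\Delta\geq9$ take $\lambda=4.55$ and $\zeta=0$. Then
$1+g(\lambda)<6.79<\lambda f(9)$. The first condition in (\ref{two}) is
immediate for special $u$ and for $d\leq2$. For $d\geq3$ put $x=\sqrt{d-1}$.
Then $\sqrt d\leq x+0.32$, and so
$$\frac{2^{-\beta_u}}{\alpha_u}\leq\frac{(2x+0.32)\,2^{-0.499x}}{0.499}<4.51,$$
the middle expression being largest when $2x+0.32=2/(0.499\ln2)$. \qed

\medskip

We now build the host graph and its cells. The same construction serves for
Propositions \ref{bip} and \ref{typical}. It starts from the following result
of Morris and Saxton \cite[Theorem 1.2]{MS}.

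\begin{thm}\label{containers}
For each $\varepsilon>0$ there is $K$ such that, for large $n$, there is a
collection of at most $2^{\varepsilon m}$ graphs on $[n]$, each with at most
$Km$ edges, such that every $C_4$-free graph on $[n]$ is a subgraph of one of
them.
\end{thm}

Fix $\varepsilon\in(0,1/2)$, and take $K\geq1$ from Theorem \ref{containers}.
Choose $\delta>0$ so small that $\rho=5K\delta+\sqrt{2K\delta}$ satisfies
\begin{equation}\label{delta}
\rho\leq\varepsilon\quad\mbox{and}\quad K\delta+Kh(\rho/K)\leq\varepsilon.
\end{equation}
From here on, $O(\cdot)$ and $o(\cdot)$ refer to $n\rightarrow\infty$. They may
depend on $\varepsilon$, $K$ and $\delta$, but on nothing else.

Let $\F$ be any non-empty family of $C_4$-free bipartite graphs with classes
$A$ and $B$, where $A\cup B=[n]$. Some graph $\Gamma_0$ with at most $Km$ edges
contains at least $2^{-\varepsilon m}|\F|$ members of $\F$, and we may assume
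that all its edges join $A$ to $B$. Apply Lemma \ref{pattern} to these members,
with $V=\Gamma_0$. We obtain a random member $\X$ of $\F$, a graph
$C\subseteq\Gamma_0$ and a set ${\cal D}$, with
\begin{equation}\label{start}
\log|\F|\leq H(\X)+(\varepsilon+K\delta)m.
\end{equation}
Call two edges {\em tied} if they form a member of ${\cal D}$, and call a
cherry tied if its edges are. There are $O(m)$ tied pairs. Since $\X$ contains
at most one cherry with given ends, part (c) of the lemma shows that
\begin{equation}\label{untied}
\mbox{two vertices are the ends of at most $4/\delta^2$ untied cherries of $C$.}
\end{equation}

At most $2K\delta n$ vertices have degree greater than $\sqrt n/\delta$ in $C$.
Delete all edges at these vertices from $C$, and call the result $\Gamma_1$.
Say that two distinct vertices are {\em twins} if they have at least
$\sqrt n/\log n$ common neighbors in $\Gamma_1$. By (\ref{untied}), twins are
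the ends of at least $\sqrt n/(2\log n)$ tied cherries, so there are
$O(n\log n)$ pairs of twins. Hence only $O(n/\log n)$ vertices have more than
$\log^2n$ twins. Delete all edges at these vertices from $\Gamma_1$ to get
$\Gamma_2$, and let $T$ be the graph on the other vertices in which twins are
adjacent.

Set $s=\lceil1/\delta\rceil$. Call two distinct vertices {\em close} if their
distance in $T$ is at most $2s$. As $T$ has maximum degree at most $\log^2n$,
there are $o(m)$ close pairs.

The host graph $\Gamma$ consists of those $uv\in\Gamma_2$ for which the
component of $v$ in the induced graph $T[N_{\Gamma_2}(u)]$ and the component of
$u$ in $T[N_{\Gamma_2}(v)]$ both have at most $s$ vertices. A {\em cell at $u$}
is a set $\{uv:v\in R\}$, where $R$ is a component of $T[N_\Gamma(u)]$. A cell
has at most $s$ edges, so any two of its edges form a cherry with close ends.

Each edge of $\Gamma$ lies in one cell at each of its endpoints. Let $G$ be the
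graph whose vertices are the cells (cells at different vertices being regarded
as distinct), and in which each edge of $\Gamma$ joins its two cells. Then $G$
is simple, and a cell $Q$ has degree $|Q|$.

Finally, obtain $\X'$ from $\X$ by deleting the edges of every cherry of $\X$
with close ends, and set $\M=\X'\cap\Gamma$. Then $\M$ has at most one edge in
each cell; in other words, it is a matching of $G$.

\begin{lemma}\label{loss}
For large $n$ we have $\E|\X\setminus\M|\leq\varepsilon m$ and
$\log|\F|\leq H(\M)+2\varepsilon m$.
\end{lemma}

\noindent{\em Proof: }Lemma \ref{pattern}(b) gives
$\E|\X\setminus C|\leq2K\delta m$. By (\ref{kst}), at most
$(\sqrt{2K\delta}+o(1))m$ edges of $\X$ lie in $C\setminus\Gamma_2$. Each close
pair is the pair of ends of at most one cherry of $\X$, so
$|\X\setminus\X'|=o(m)$.

It remains to count the edges of $\X'$ in $\Gamma_2\setminus\Gamma$. Each joins
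some vertex $u$ to a component $R$ of $T[N_{\Gamma_2}(u)]$ with $|R|>s$. No two
$\X'$-neighbors of $u$ are close. So the balls of radius $s$ in $T[R]$ around
those that lie in $R$ are disjoint, and each ball has more than $s$ vertices.
Thus $u$ has at most $|R|/s$ such neighbors in $R$. Summing over $u$ and $R$
gives at most $2|\Gamma_2|/s\leq2K\delta m$ edges.

Altogether $\E|\X\setminus\M|\leq\rho m$ for large $n$. By (\ref{sparse}),
$$H(\X)\leq H(\M)+H(\X\setminus\M)\leq H(\M)+Kh(\rho/K)m.$$
Both assertions now follow from (\ref{delta}) and (\ref{start}). \qed

\medskip

Call a pair of distinct vertices $u,w$ {\em bad} if
$T[N_\Gamma(u)\cap N_\Gamma(w)]$ has at least two components. If the pair is
not bad, then the edges from $u$ to $N_\Gamma(u)\cap N_\Gamma(w)$ all lie in
one cell at $u$, and likewise for $w$.

\begin{lemma}\label{cells}
Only $o(n^2)$ cherries of $\Gamma$ have a bad pair of ends, and
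$$S(G)\leq\psi(A,B)+o(m).$$
\end{lemma}

\noindent{\em Proof: }A bad pair $u,w$ has common neighbors $v,v'$ that are not
twins. The $4$-cycle $uvwv'$ is never contained in $\X$, so by Lemma
\ref{pattern}(c) two of its edges are tied. If one of these is at $u$ and the
other at $w$, the tied pair leaves $O(1)$ possibilities for $\{u,w\}$.
Otherwise they form a cherry with ends $v,v'$, centered at $u$ say. Then $w$ is
one of the fewer than $\sqrt n/\log n$ common neighbors of $v$ and $v'$. So
there are $O(n^2/\log n)$ bad pairs. The first assertion follows from
(\ref{untied}) and the fact that there are $O(m)$ tied cherries.

For $uv\in\Gamma$ set $y(u,v)=|Q|^{-1/2}$, where $Q$ is the cell at $u$
containing $uv$. Set $y(u,v)=0$ for $uv\notin\Gamma$. If $u,w$ are distinct, do
not form a bad pair, and have $j\geq1$ common neighbors in $\Gamma$, then
$y(u,v)$ and $y(w,v)$ are at most $j^{-1/2}$ at each common neighbor $v$. Hence
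$\sum_vy(u,v)y(w,v)\leq1$. Since $y\leq1$, the terms with $u=w$ in the next sum
contribute $O(m)$ and the bad pairs contribute $o(n^2)$. Therefore
$$\sum_{v\in B}\Big(\sum_{u\in A}y(u,v)\Big)^2
=\sum_{u,w\in A}\sum_{v\in B}y(u,v)y(w,v)\leq|A|^2+o(n^2).$$
Summing over the cells $Q$ at vertices of $A$ and using Cauchy--Schwarz,
$$\sum_Q\sqrt{|Q|}=\sum_{v\in B}\sum_{u\in A}y(u,v)\leq|A|\sqrt{|B|}+o(m).$$
Adding the same bound with $A$ and $B$ interchanged finishes the proof. \qed

\medskip

\noindent{\em Proof of Proposition \ref{bip}: }Let $\F$ be the family of all
the graphs being counted. By Lemmas \ref{loss}, \ref{match} and \ref{cells},
$$\log|\F|\leq\log\mu(G)+2\varepsilon m\leq\frac{S(G)}2+2\varepsilon m
\leq\frac{\psi(A,B)}2+(2\varepsilon+o(1))m.$$
Here $\varepsilon$ may be taken as small as we please. \qed

\medskip

\noindent{\em Proof of Proposition \ref{main}: }A lattice is determined by its
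covering pairs. In Lemma \ref{twolevel} there are at most
$2^n(n^2+1)^{5n^{4/3}}=2^{o(m)}$ choices for the partition together with the
covering pairs outside $A\times B$. By Proposition \ref{bip} and (\ref{psi}),
there are at most $2^{\nu+o(m)}$ choices for the covering pairs in $A\times B$.
The matching lower bound is (\ref{lower}). \qed

\medskip

\noindent{\em Proof of Proposition \ref{typical}: }We show that if
$\varepsilon$ is small in terms of $\gamma$ and $n$ is large, then every family
of at least $2^{\nu-\varepsilon m}$ lattices on $[n]$ has a member satisfying
(i) and (ii). In view of (\ref{lower}), this proves the proposition with
$c=\varepsilon/2$. We write $\eta$ for any quantity whose absolute value is
bounded, for large $n$, by a function of $\varepsilon$ that tends to $0$ with
$\varepsilon$. Its value may change from one occurrence to the next.

For each lattice in the family choose a partition $A\cup B$ as in Lemma
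\ref{twolevel}. Choose also a maximal collection of disjoint comparable pairs
inside $A$, and another inside $B$. At the cost of a factor $2^{o(m)}$, we may
pass to a subfamily in which the partition, the two collections and the
covering pairs outside $A\times B$ are the same for all members. Let $\F$
consist of the graphs of covering pairs in $A\times B$ of these lattices. Then
$\log|\F|\geq\nu-2\varepsilon m$. Apply the construction above to $\F$.

Write $S=S(G)$ and $\kappa=\kappa(G)$. Lemmas \ref{match}, \ref{loss} and
\ref{cells} give
$$\nu-4\varepsilon m\leq H(\M)\leq0.499\,S+0.002\,\kappa,\qquad
2\kappa\leq S\leq\psi(A,B)+o(m).$$
Together with (\ref{psi}), these force
\begin{equation}\label{tight}
\kappa=\nu+\eta m,\quad S-2\kappa=\eta m,\quad
|A|=(1/2+\eta)n,\quad|B|=(1/2+\eta)n.
\end{equation}

We first count edges. Let $\Gamma^*\subseteq\Gamma$ consist of the $\kappa$
edges that form components of $G$, that is, the edges both of whose cells are
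singletons. The cells containing the other edges of $\Gamma$ satisfy
$\sum\sqrt{|Q|}=S-2\kappa$. So $|\M\setminus\Gamma^*|\leq S-2\kappa$, and Lemma
\ref{shearer}, applied to these cells, gives
$H(\M\setminus\Gamma^*)\leq S-2\kappa$. By (\ref{tight}) it follows that
$H(\M\cap\Gamma^*)=\kappa+\eta m$. On the other hand, conditioning on
${\bf j}=|\M\cap\Gamma^*|$ and using $h(1/2+x)\leq1-2x^2$, we have
$$H(\M\cap\Gamma^*)\leq\log(\kappa+1)+\kappa
-\frac2\kappa\,\E\left[({\bf j}-\kappa/2)^2\right].$$
Hence $\E|{\bf j}-\kappa/2|=\eta m$. With Lemma \ref{loss}, this shows that
\begin{equation}\label{half}
\mbox{some member of $\F$ has $\nu/2+\eta m$ edges.}
\end{equation}

Next we show that there are few disjoint comparable pairs. Write the chosen
pairs in $A$ as $a<\sigma(a)$ for $a\in P$, and note that $\sigma$ is
injective. Let $d(u,w)$ be the number of common neighbors of $u$ and $w$ in
$\Gamma^*$, so that $d(u,u)$ is a degree. The ends of a cherry of $\Gamma^*$
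are not twins, since otherwise its edges would share a cell. Moreover all
degrees are $O(\sqrt n)$, there are $O(m)$ tied cherries, and (\ref{untied})
holds. These facts give
\begin{equation}\label{codeg}
d(u,w)<\frac{\sqrt n}{\log n}\ \mbox{ for $u\neq w$},\qquad
\sum_{u,w}d(u,w)^2=O(n^2).
\end{equation}

By convexity and (\ref{tight}), the sum of $d(u,w)$ over ordered pairs of
distinct $u,w\in A$ is at least $\kappa^2/|B|-\kappa=|A|^2+\eta n^2$. By Lemma
\ref{cells} the bad pairs contribute $o(n^2)$. Any other pair contributes at
most $1$, because the cells of edges of $\Gamma^*$ are singletons. So
$d(u,w)\geq1$ for all but $\eta n^2$ pairs in $A\times A$. It follows that the
set
$$\Pi=\{(a,x)\in P\times A:\ x\notin\{a,\sigma(a)\},\ d(a,x)\geq1,\
d(\sigma(a),x)\geq1\}$$
has size $|P||A|+\eta n^2$.

We claim that $|\Pi|=o(n^2)$. For each $(a,x)\in\Pi$ choose $b,b'\in B$ with
$$ab,\ xb,\ xb',\ \sigma(a)b'\in\Gamma^*.$$
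If $b=b'$, there are at most $n$ choices for $a$, then fewer than
$\sqrt n/\log n$ for $b$, and then $O(\sqrt n)$ for $x$. This accounts for
$o(n^2)$ pairs.

Suppose that $b\neq b'$. Then no member of $\F$ contains all four edges.
Indeed, in the corresponding lattice we would have $x=b\wedge b'$, while $a<b$
and $a<\sigma(a)<b'$. This gives $a<x<b$, contradicting $a\lessdot b$. So by
Lemma \ref{pattern}(c), two of the four edges are tied. There are three cases.

If exactly one of the two tied edges is at $x$, the tied pair leaves $O(1)$
possibilities for $(a,x)$. This accounts for $O(m)$ pairs.

If the tied edges are $ab$ and $\sigma(a)b'$, there are $O(m)$ choices for
$(a,b,b')$, and by (\ref{codeg}) fewer than $\sqrt n/\log n$ for $x$. This
accounts for $o(n^2)$ pairs.

Finally, suppose that the tied edges are $xb$ and $xb'$. Let $r(b,b')$ be the
number of $a\in P$ with $ab,\sigma(a)b'\in\Gamma^*$. By Cauchy--Schwarz and
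(\ref{codeg}),
$$\sum_{b,b'\in B}r(b,b')^2
=\sum_{a,a'\in P}d(a,a')\,d(\sigma(a),\sigma(a'))=O(n^2).$$
The number of pairs in this case is at most the sum of $r(b,b')$ over the
$O(m)$ triples $(b,x,b')$ that form tied cherries of $\Gamma^*$. By
Cauchy--Schwarz again, this sum is at most
$$\Big(O(m)\sum_{b\neq b'}d(b,b')\,r(b,b')^2\Big)^{1/2}
=O\big(n^2/\sqrt{\log n}\big).$$

This proves the claim, and so $|P|=\eta n$. Reversing the order and
interchanging $A$ and $B$, we see in the same way that there are $\eta n$
chosen pairs in $B$. Remove the elements of all chosen pairs from $A$ and $B$.
By maximality, what remains are antichains $A'$ and $B'$ in every lattice of
the subfamily, each of size $(1/2+\eta)n$. By (\ref{kst}) and Lemma
\ref{twolevel}, only $\eta m$ covering pairs lie outside $A'\times B'$. So when
$\varepsilon$ is small enough, the lattice given by (\ref{half}) satisfies (i)
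and (ii). \qed

\begin{thebibliography}{99}

\bibitem{BR}
B. Bollob\'as and I. Rival, The maximal size of the covering graph of a
lattice, {\em Algebra Universalis} {\bf 9} (1979), 371--373.

\bibitem{CS}
M. Campos and W. Samotij, Towards an optimal hypergraph container lemma,
arXiv:2408.06617.

\bibitem{CFGS}
F. Chung, P. Frankl, R. Graham and J. Shearer, Some intersection theorems for
ordered sets and graphs, {\em J. Combin. Theory Ser. A} {\bf 43} (1986),
23--37.

\bibitem{GT}
D. Galvin and P. Tetali, On weighted graph homomorphisms, in {\em Graphs,
Morphisms and Statistical Physics}, DIMACS Ser. Discrete Math. Theoret. Comput.
Sci. {\bf 63} (2004), 97--104.

\bibitem{Ingham}
A. E. Ingham, On the difference between consecutive primes, {\em Quart. J.
Math.} {\bf 8} (1937), 255--266.

\bibitem{Kahn}
J. Kahn, An entropy approach to the hard-core model on bipartite graphs,
{\em Combin. Probab. Comput.} {\bf 10} (2001), 219--237.

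\bibitem{KR}
D. J. Kleitman and B. L. Rothschild, Asymptotic enumeration of partial orders
on a finite set, {\em Trans. Amer. Math. Soc.} {\bf 205} (1975), 205--220.

\bibitem{KW80}
D. J. Kleitman and K. J. Winston, The asymptotic number of lattices,
{\em Ann. Discrete Math.} {\bf 6} (1980), 243--249.

\bibitem{KW82}
D. J. Kleitman and K. J. Winston, On the number of graphs without $4$-cycles,
{\em Discrete Math.} {\bf 41} (1982), 167--172.

\bibitem{KL}
W. Klotz and L. Lucht, Endliche Verb\"ande, {\em J. Reine Angew. Math.}
{\bf 247} (1971), 58--68.

\bibitem{KS}
G. Kozma and W. Samotij, Lower tails via relative entropy, {\em Ann. Probab.}
{\bf 51} (2023), 665--698.

\bibitem{MS}
R. Morris and D. Saxton, The number of $C_{2\ell}$-free graphs, {\em Adv.
Math.} {\bf 298} (2016), 534--580.

\bibitem{RT}
P. Raghavendra and N. Tan, Approximating CSPs with global cardinality
constraints using SDP hierarchies, {\em Proc. 23rd ACM--SIAM Symposium on
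Discrete Algorithms} (2012), 373--387.

\bibitem{Y1}
T. Yang, The number of $C_4$-free graphs, arXiv:2610.39595.

\bibitem{Y2}
T. Yang, Hypergraph containers with deferred constraints, arXiv:2611.39808.

\end{thebibliography}

\end{document}
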